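\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\allowdisplaybreaks\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\de}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\dist}{dist}

\title[Polygonization of edge dislocations]{Polygonization of edge dislocations with increasing tangential strain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
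\maketitle

\begin{abstract}
We study $n$ edge dislocations in a linearly elastic crystal that is bent by a prescribed tangential strain of order $n$. The minimal renormalized energy is computed up to $o(n)$, for every Lipschitz cross section and every elasticity tensor. Minimizers are shown to polygonize: all but $o(n)$ dislocations belong to walls that are perpendicular to the Burgers vector and locally equispaced. The spacing inside a wall is of order $n^{-3/4}$, and the distance between walls is of order $n^{-1/4}$. No arrangement of the dislocations is assumed.
\end{abstract}

\section{Introduction}

A plastically bent crystal contains edge dislocations of one sign, whose density is proportional to the curvature, as shown by Nye \cite{Nye}. When the crystal is annealed, these dislocations line up in walls perpendicular to the slip direction, and the bent lattice planes become polygons. This phenomenon, called \emph{polygonization}, was observed by Cahn \cite{Cahn} (see also \cite{Gilman}) and is the classical example of dislocation patterning. It is explained by the formula of Read and Shockley \cite{RS}, which gives a low energy to a regular wall. That explanation compares configurations chosen in advance. It does not show that walls are optimal among all configurations, nor how many of them should form.

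A variational setting for such questions was introduced by Lucardesi, Morandotti, Scala, and Zucco \cite{LMSZ1,LMSZ2}. They force $n$ screw dislocations into a crystal by prescribing the tangential strain on its boundary, and ask where the minimizers of the renormalized energy go as $n\to\infty$. They compute the $\Gamma$-limit at order $n^2$ and deduce that, for nonnegative data, the dislocations accumulate on the boundary; for Ginzburg--Landau vortices this goes back to \cite{SaSo}.

\smallskip

In this paper we answer the same question for edge dislocations under bending, down to the scale of the individual defects. Throughout, $\Omega\subset\R^2$ is a bounded connected open set with Lipschitz boundary and unit tangent $\tau$. The elasticity tensor $\C$ is symmetric, positive definite on symmetric matrices, and zero on skew ones. We fix a positive Lipschitz function $\rho=\rho(x_1)$, the curvature, with $\int_\Omega\rho\de x=1$. If $\Theta$ is a primitive of $\rho$, the bending field and its tangential trace are
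\[
\beta^*\coloneqq\Theta(x_1)\,\mathsf J,\qquad \mathsf J\coloneqq e_1\otimes e_2-e_2\otimes e_1,\qquad f\coloneqq\beta^*\tau .
\]
The field $\beta^*$ is stress free and $\Curl\beta^*=\rho e_1$. Hence the boundary strain $nf$ has circulation $ne_1$, and we accommodate it by $n$ dislocations with Burgers vector $e_1$, placed at distinct points $a_1,\dots,a_n\in\Omega$. The cores are described by a smooth probability density $\varphi$ supported in the unit disk, and the elastic energy is
\[
\cE_\epsilon(a)\coloneqq\inf\Big\{\frac12\int_\Omega\C\beta:\beta\de x\ :\ \Curl\beta=e_1\sum_{i=1}^n\varphi_\epsilon(\cdot-a_i)\text{ in }\Omega,\ \ \beta\tau=nf\text{ on }\partial\Omega\Big\}.
\]
The material enters our results through
\[
P(\xi)\coloneqq\C^{-1}(\xi^\perp\otimes\xi^\perp):(\xi^\perp\otimes\xi^\perp),\qquad
\kappa\coloneqq\frac1{4\pi^2}\int_\R\frac{\mathrm dt}{P(t,1)},\qquad A\coloneqq\frac1{2\kappa P(1,0)} .
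\]
For an isotropic material, $\kappa$ is the usual prelogarithmic factor and $A=4\pi$. As the core radius $\epsilon$ tends to zero,
\begin{equation}\label{ren}
\cE_\epsilon(a)=\kappa n\big(|\log\epsilon|+c_\varphi\big)+\cE_0(a)+o(1),
\end{equation}
where the constant $c_\varphi$ and the \emph{renormalized energy} $\cE_0$ are given in Section~\ref{sec2} (compare \cite{CL}).

Our first result is the expansion of the minimal energy. For $x\in\Omega$, let $\ell(x)$ be the length of the longest vertical open segment in $\Omega$ that contains $x$.

\begin{theorem}[Energy]\label{T1}
There is a universal constant $\gamma\in\R$, defined by \eqref{gamma} below, such that, as $n\to\infty$,
\[
\inf\cE_0=\kappa n\Big(-\frac34\log n+e_*\Big)+o(n),\qquad
e_*\coloneqq\gamma-\log2\pi+\frac14\int_\Omega\rho\log\frac{A}{\rho^3\ell^2}\de x .
\]
\end{theorem}

The main result describes the minimizers. It concerns typical dislocations, so we let the index $i$ be uniformly distributed in $\{1,\dots,n\}$. We denote by $d_i$ the distance from $a_i$ to the nearest other dislocation, and by $\mu^n\coloneqq\frac1n\sum_j\delta_{a_j}$ the empirical measure.

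\begin{theorem}[Polygonization]\label{T2}
For every $n$, let $a=(a_1,\dots,a_n)$ be a configuration with $\cE_0(a)\le\inf\cE_0+o(n)$. Then the following hold as $n\to\infty$.
\begin{itemize}
\item[(i)] The measures $\mu^n$ converge weakly-* to $\rho\de x$ on $\Omega$.
\item[(ii)] Seen from $a_i$, the configuration is a perfect vertical wall:
\[
\sum_{j=1}^n\delta_{(a_j-a_i)/d_i}\longrightarrow\sum_{k\in\Z}\delta_{ke_2}\qquad\text{vaguely, in probability.}
\]
\item[(iii)] The spacing $d_i$ is of order $n^{-3/4}$, that is, the laws of $\log(n^{3/4}d_i)$ are tight.
\item[(iv)] Let $n^{-1/4}\ll L_n\ll1$ and $\delta>0$. Divide the plane into cells of width $\delta n^{-1/4}$ and height $L_n$ by a uniformly translated grid, and let $N_i$ be the number of dislocations in the cell of $a_i$. Then
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\mathbb P\Big(\Big|\frac{N_id_i}{L_n}-1\Big|>\eps\Big)=0\qquad\text{for every }\eps>0 .
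\]
\end{itemize}
\end{theorem}

\begin{remark}
Statement (i) is Nye's relation. Statement (iv) says that the cell of $a_i$ contains, to leading order, as many dislocations as a single wall of spacing $d_i$ crossing it from bottom to top. Thus the walls persist over every height $L_n=o(1)$, and they are isolated on the scale $n^{-1/4}$. By (iii) and (iv), for every $\eps>0$ and every small $\delta$, all but $\eps n$ dislocations lie in cells of total area $O_\eps(\delta)$. The rest of the crystal forms the grains. We do not exclude $o(n)$ exceptional dislocations, and we do not compute the numerical value of $\gamma$.
\end{remark}

\begin{remark}
The exponents come from the following balance. In walls at mutual distance $D$ the dislocations have spacing $1/(nD)$, which gives the energy $-n\log(nD)$ and favors few walls. Such walls displace the lattice planes by $nD^2$ from the smooth bent shape. This displacement must vanish at both ends of each vertical chord, at a cost of order $n^2D^4/\ell^2$. The optimal distance is $D\approx(\ell^2/n)^{1/4}$. In physical units this is $(b\ell^2/K)^{1/4}$, where $b$ is the length of the Burgers vector and $K$ is the curvature. In the construction that attains the minimum up to $o(n)$, the walls branch as they approach the boundary.
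\end{remark}

The closest earlier result is that of Mora, Rondi, and Scardia \cite{MRS}, extended to general anisotropies in \cite{CS}. They prove that the mean-field energy of positive edge dislocations in the plane, with a quadratic confinement, is minimized by one vertical wall. In the bending problem the mean-field minimizer is diffuse, by Theorem~\ref{T2}(i), so the walls are a discrete effect that the mean-field energy does not detect. Read--Shockley energies for a single grain boundary are derived in \cite{LL,FGS}. Piecewise constant rotations are obtained in \cite{FPP} from the plasticity model of \cite{GLP}, at an energy scale that does not resolve the spacing of the dislocations. In \cite{GPPS} periodic walls are part of the model, and in \cite{LN} polygonization is studied with a postulated boundary energy. Equal spacing is known for defects constrained to a line, see \cite{SS1d,Leble,PS}. To our knowledge, Theorem~\ref{T2} is the first proof that unconstrained dislocations in an elastic body form a family of regular walls.

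We use several known ideas. The representation of an anisotropic kernel as an average of one-dimensional logarithms is taken from Carrillo and Shu \cite{CS}. The convexity argument for points on a line is classical \cite{Ven}. The branching construction follows Kohn and M\"uller \cite{KM}; see \cite{CO} for branching in plasticity and \cite{CGOS} for a reduced branching functional in superconductivity. Stratified random sampling comes from discrepancy theory \cite{BC}. The main new step is Lemma~\ref{split}. It bounds the energy of an arbitrary configuration from below by an elastic term, a Read--Shockley entropy, and a defect that measures the deviation from regular walls, with an arbitrarily small loss per dislocation.

In Section~\ref{sec2} we rewrite the renormalized energy. Section~\ref{sec3} introduces the problem that defines $\gamma$ and contains the estimates from below. The upper bound and the two theorems are proved in Section~\ref{sec4}.

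\subsection*{Notation}
We write $\xi^\perp=(-\xi_2,\xi_1)$, $(\Curl\beta)_i=\partial_1\beta_{i2}-\partial_2\beta_{i1}$, $\hat u(\xi)=\int e^{-\mathrm i\xi\cdot x}u\de x$, and $\rho_\Omega\coloneqq\rho(x_1)1_\Omega$. We fix an even smooth probability density $\psi$ supported in $(-1,1)$. The densities $\varphi_r$ and $\psi_r$ are the rescalings of $\varphi$ and $\psi$ to scale $r$. We set $\Lambda(z)\coloneqq(1-|z|)_+$. For a measure $\omega$ of total mass zero, $\|\omega\|_*$ is the supremum of $\int u\de\omega$ over $1$-Lipschitz functions $u$. Unless stated otherwise, the constants $c,C>0$ depend only on $\Omega,\C,\rho,\varphi,\psi$.

\section{The renormalized energy}\label{sec2}

For a measure $\omega$ on $\overline\Omega$ of total mass zero, let
\[
\cQ_\Omega(\omega)\coloneqq\inf\Big\{\frac1{2\kappa}\int\C\beta:\beta\de x\ :\ \beta\in L^2(\R^2),\ \beta=0\text{ outside }\Omega,\ \Curl\beta=\omega e_1\text{ in }\R^2\Big\},
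\]
and let $\cQ(\omega)$ be the same infimum without the condition outside $\Omega$. Both are quadratic forms. Subtracting $n\beta^*$ from the strain gives $\cE_\epsilon(a)=\kappa\cQ_\Omega\big(\sum_i\varphi_\epsilon(\cdot-a_i)-n\rho_\Omega\big)$.

The constraint on the curl reads $\mathrm i\hat\beta\xi^\perp=\hat\omega e_1$. It prescribes $\hat\beta:\xi^\perp\otimes\xi^\perp=\mathrm i\xi_2\hat\omega$, and its other component determines the skew part of $\hat\beta$. Minimizing for each $\xi$, we find
\begin{equation}\label{fourier}
\cQ(\omega)=\frac1{(2\pi)^2}\int_{\R^2}\frac{\xi_2^2}{2\kappa P(\xi)}|\hat\omega(\xi)|^2\de\xi .
\end{equation}
The minimizer $\beta^\infty$ is the convolution of $\omega$ with a kernel that is homogeneous of degree $-1$ and smooth outside the origin.

The function $w(t)\coloneqq1/(4\pi^2\kappa P(t,1))$ is a probability density, and
\begin{equation}\label{w}
c(1+|t|)^{-4}\le w(t)\le C(1+|t|)^{-4},\qquad w(t+s)+|w''(t+s)|\le C(1+s^4)w(t).
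\end{equation}
For an even function $q$ on $\R$ we define
\[
[q](x)\coloneqq\int_\R q(x_2+tx_1)\,w(t)\de t .
\]
The Fourier transform of $[q]$ at $\xi=(tk,k)$ is $2\pi\hat q(k)w(t)/|k|$, so that
\begin{equation}\label{slice}
\iint[q](x-x')\de\omega\de\omega=\frac1{2\pi}\iint\hat q(k)\,|\hat\omega(tk,k)|^2\,w(t)\de k\de t .
\end{equation}
On functions of mean zero, the transform of $-\log|\cdot|$ is $\pi/|k|$. Therefore \eqref{fourier} becomes
\[
\cQ(\omega)=\iint V(x-x')\de\omega\de\omega,\qquad V\coloneqq\big[-\log|\cdot|\big].
\]
The function $V(x)+\log|x|$ is homogeneous of degree zero, continuous outside the origin, and zero on the vertical axis. In the isotropic case it equals $x_1^2/|x|^2$.

The effect of the boundary is the nonnegative quadratic form $\cB\coloneqq\cQ_\Omega-\cQ$.

\begin{lemma}\label{bdry}
If $\omega$ has mass zero and finite energy, is supported in $\overline B_r(x)$, and $B_{2r}(x)\subset\Omega$, then
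\begin{equation}\label{B1}
\cB(\omega)\le Cr^{-2}\|\omega\|_*^2 .
\end{equation}
Moreover, if $x\in\Omega$ and $r=\frac12\dist(x,\partial\Omega)$, then $\cQ_\Omega(\varphi_r(\cdot-x)-\rho_\Omega)\le C(1+|\log r|)$.
\end{lemma}
\begin{proof}
By scaling we may assume $x=0$ and $r=1$ in \eqref{B1}. Outside $B_{3/2}$ we have $|\beta^\infty(x')|\le C\|\omega\|_*|x'|^{-2}$. There the field is curl free and, by its decay, has no circulation, so it is a gradient $\nabla u$. We normalize $u$ to vanish at infinity. Let $\zeta$ be a cutoff equal to $0$ in $B_{3/2}$ and to $1$ outside $B_2$. Then $\beta^\infty-\nabla(\zeta u)$ is admissible for $\cQ_\Omega$, and the minimality of $\beta^\infty$ gives $\cB(\omega)\le C\|\nabla(\zeta u)\|_2^2\le C\|\omega\|_*^2$.

For the second claim, take as first row of $\beta$ the rotated gradient of the solution of the Neumann problem in $\Omega$ with right-hand side $\varphi_r(\cdot-x)-\rho_\Omega$, and as second row zero. The squared norm of this right-hand side in the dual of $H^1(\Omega)$ is at most $C(1+|\log r|)$.
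\end{proof}

By \eqref{B1}, the family $\varphi_\epsilon(\cdot-x)-\rho_\Omega$ is Cauchy for the Hilbert seminorm $\cB^{1/2}$ as $\epsilon\to0$, locally uniformly in $x\in\Omega$. Hence $\cB$ and the bound \eqref{B1} extend to measures with finitely many atoms in $\Omega$. For these we set
\[
W(\omega)\coloneqq\iint_{x\ne x'}V(x-x')\de\omega\de\omega+\cB(\omega).
\]
Then \eqref{ren} holds with
\[
c_\varphi\coloneqq\iint V(x-x')\varphi(x)\varphi(x')\de x\de x',\qquad\cE_0(a)=\kappa\,W\big(n\mu^n-n\rho_\Omega\big).
\]
Lemma~\ref{bdry} and the triangle inequality for $\cB^{1/2}$ also give
\begin{equation}\label{one}
W(\delta_x-\rho_\Omega)\le C\big(1+|\log\dist(x,\partial\Omega)|\big).
\end{equation}

Finally, let $\nu_1,\nu_2,\dots$ be finitely many independent random sums of Dirac masses, each with a fixed number of terms. Assume that their means $\bar\nu_k$ have finite energy, integrate $|\log\dist(\cdot,\partial\Omega)|$, and have total mass $n$ altogether. When we expand the quadratic expression $W$, the mixed terms have mean zero. Thus
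\begin{equation}\label{sample}
\E\,W\Big(\sum_k\nu_k-n\rho_\Omega\Big)=\cQ_\Omega\Big(\sum_k\bar\nu_k-n\rho_\Omega\Big)+\sum_k\E\,W(\nu_k-\bar\nu_k).
\end{equation}

\section{Auxiliary lemmas}\label{sec3}

We begin with the reduced problem that defines $\gamma$. Its variables are a rescaled horizontal coordinate $z$ and the height $y$. For $d>0$ let $p_d(z)\coloneqq-\frac12\dist(z,d\Z)^2$. Then $1+p_d''$ consists of atoms of mass $d$ at mutual distance $d$.

A \emph{pattern of mesh $d$} is a Lipschitz function $v$ on $\R\times[0,1]$, periodic in $z$ with some period $B$, such that $v(\cdot,0)=v(\cdot,1)$ is a translate of $p_d$ and
\[
1+v_{zz}(\cdot,y)=\sum_km_k(y)\,\delta_{Z_k(y)} .
\]
Here the functions $Z_k<Z_{k+1}$ and $m_k>0$ are smooth on $[0,1]$, and there are finitely many in each period. The curves $Z_k$ represent walls of strength $m_k$. Summing over one period, we define
\begin{equation}\label{gamma}
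\cJ(v)\coloneqq\frac1B\int_0^1\Big(\int_0^Bv_y^2\de z-\sum_km_k\log m_k\Big)\de y,\qquad
\gamma\coloneqq\lim_{d_0\to0}\ \inf_{\text{mesh}\,\le\,d_0}\cJ(v).
\end{equation}

The trace $p_d$ can be connected to zero by a \emph{branching layer} on $\R\times[-2d,0]$. Given an integer $j_*$ and $d_j\coloneqq2^{-j}d$, this is the function that equals $p_{d_j}$ at $y=-2d+2d_j$ for $0\le j\le j_*$, vanishes at $y=-2d$, and is affine in $y$ in between. For $j<j_*$, the $j$-th sublayer has thickness $d_j$. In it $|v_y|\le Cd_j$, and $1+v_{zz}$ consists of three vertical walls in each period $d_j$, with strengths affine in $y$ and of mean comparable to $d_j$. In the last sublayer $1+v_{zz}$ is still nonnegative, but it has a diffuse part.

For a finite measure $\lambda\ge0$ on $\R$, the entropy at resolution $\delta\le1$ is
\[
H_\delta(\lambda)\coloneqq-\frac1\delta\int_\R\lambda([z,z+\delta))\log\lambda([z,z+\delta))\de z .
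\]
This is the mean of $-\sum_I\lambda(I)\log\lambda(I)$ over the translates of a grid of intervals $I$ of length $\delta$. We use four elementary facts.
\begin{itemize}
\item[(H1)] $H_d\le H_\delta$ if $d/\delta$ is an integer, because $-m\log m$ is subadditive.
\item[(H2)] $H_d(\lambda*\psi_{\eps d})\le H_d(\lambda)+C\eps|\log\eps|\,\lambda(\R)$ for $\eps\le\frac12$. Indeed, a displacement of at most $\eps d$ changes the index of the interval by a random variable in $\{-1,0,1\}$, which is nonzero with probability at most $\eps$, and Shannon entropy is subadditive.
\item[(H3)] $H_\delta(\lambda)\ge-C\int\lambda([z,z+1))^{3/2}\de z$, because $\log m\le m^{1/2}$.
\item[(H4)] On a space of bounded measure, $m\mapsto\int m\log m$ is uniformly continuous in $L^1$ on every set of nonnegative functions that is bounded in $L^2$.
\end{itemize}

Let $\bar\rho$ be a constant in a fixed compact subset of $(0,\infty)$, let $\ell\le\operatorname{diam}\Omega+1$, and let $B\ge3$. We call a continuous function $U$ on $[0,B]\times[0,\ell]$ \emph{admissible} if it is smooth in $y$, vanishes for $y\in\{0,\ell\}$, and satisfies $\bar\rho+U_{zz}\ge0$. We denote by $\lambda_y$ the restriction of $\bar\rho+U_{zz}(\cdot,y)$ to $(1,B-1)$, and we set
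\[
\cJ_\delta(U)\coloneqq\frac1{B\ell}\int_0^\ell\Big(A\int_0^BU_y^2\de z+H_\delta(\lambda_y)\Big)\de y .
\]

\begin{lemma}\label{reduced}
The constant $\gamma$ is finite, and $\cJ_\delta(U)\ge-C$ for every admissible $U$. Moreover, given $\ell_0,\eps>0$, there is $\delta_0>0$ with the following property. If $\delta<\delta_0$, if $B$ is large enough depending on $\delta$, and if $\ell\ge\ell_0$, then every admissible $U$ satisfies
\begin{equation}\label{red}
\cJ_\delta(U)\ge\bar\rho\Big(\gamma+\frac14\log\frac A{\bar\rho^3\ell^2}\Big)-\eps .
\end{equation}
\end{lemma}
\begin{proof}
Let $\|\cdot\|$ be the $L^2$ norm for the measure $\mathrm dz\de y/(B\ell)$, and let $e\coloneqq\|U_y\|^2$. Testing $\bar\rho+U_{zz}$ with a bump function, we bound $\lambda_y([z,z+1))$ by $C$ plus $C$ times the integral of $|U(\cdot,y)|$ over $(z-1,z+2)\cap(0,B)$. By Poincar\'e's inequality in $y$ and by (H3),
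\begin{equation}\label{coer}
\|\lambda_y([z,z+1))\|^2\le C(1+e),\qquad\cJ_\delta(U)\ge Ae-C(1+e)^{3/4}\ge-C .
\end{equation}
The same computation bounds $\cJ$ from below on patterns of mesh at most $1$, so $\gamma>-\infty$.

Now assume $e\le E$ and fix a small $\eps_1>0$. In Steps 1--3 we construct a pattern from $U$, with constants that may depend on $E$ and $\ell_0$.

\emph{Step 1: choice of the mesh.} Extend $U$ by zero in $z$. For each $d=2^j\delta\le\eps_1$, $j\ge0$, let $U^d$ be the convolution of $U$ in $z$ with $\psi_{\eps_1d}$. By Plancherel's theorem,
\[
\sum_d(\eps_1d)^4\|U^d_{zzy}\|^2\le Ce .
\]
The number of terms diverges as $\delta\to0$. Hence, if $\delta$ is small, one of these values $d$ satisfies $d^2\|U^d_{zzy}\|\le\eps_1$.

\emph{Step 2: cutoff.} Let $\zeta(z)\coloneqq(1-\eta)\zeta_0(z/B)$, where $\zeta_0\in C_c^\infty(0,1)$ takes values in $[0,1]$ and equals $1$ on $[\eta,1-\eta]$. Set $v\coloneqq\zeta U^d$. For fixed $\delta$ and $\eta$, as $B\to\infty$, we have $|U^d|+|U^d_z|=O(B^{1/2})$, because $\int U(\cdot,y)^2\de z\le CBe$ for each $y$. Therefore
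\[
\bar\rho+v_{zz}=\zeta(\bar\rho+U^d_{zz})+(1-\zeta)\bar\rho+O(B^{-1/2})>0
\]
for large $B$. Also $\|v_y\|\le\|U_y\|$ and $d^2\|v_{zzy}\|\le2\eps_1$. We extend $v$ by zero up to the next multiple of $d$, and then periodically.

Consider the masses given to $[z,z+d)$ by $\bar\rho+v_{zz}$ and by $\lambda_y*\psi_{\eps_1d}$. By \eqref{coer}, as functions of $(z,y)$ they are bounded in the normalized $L^2$ norm, and their normalized $L^1$ distance is $O(\eta^{1/2})+o(1)$. Choose $\eta$ small and then $B$ large. By (H4), (H2), and (H1), the entropy per unit area of $\bar\rho+v_{zz}$ at resolution $d$ exceeds the entropy term of $\cJ_\delta(U)$ by at most $C\eps_1|\log\eps_1|$.

\emph{Step 3: polygonal approximation.} For each $y$, let $\frac12\bar\rho z^2+\tilde v$ be the supremum of the tangent lines to the strictly convex function $\frac12\bar\rho z^2+v$ at the points $z_k=z_0+kd$. Then $\bar\rho+\tilde v_{zz}$ has one atom in each interval $(z_k,z_{k+1})$. This atom has the mass and the barycenter of $\bar\rho+v_{zz}$ on that interval, and both are smooth in $y$. For a suitable $z_0$, the entropy of the atoms, integrated in $y$, is at most its mean over $z_0$, which was estimated in Step 2. Where the $k$-th tangent is active,
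\[
\tilde v_y(z,y)=v_y(z_k,y)+v_{zy}(z_k,y)(z-z_k),\qquad|z-z_k|<d .
\]
Taylor's formula gives $\|\tilde v_y-v_y\|\le Cd^2\|v_{zzy}\|\le C\eps_1$. For $y\in\{0,\ell\}$ we have $\tilde v=\bar\rho\,p_d(\cdot-z_0)$.

Let $\alpha\coloneqq(\ell^2/(A\bar\rho))^{1/4}$. Then $\bar v(z,y)\coloneqq\tilde v(\alpha z,\ell y)/(\bar\rho\alpha^2)$ is a pattern of mesh $d/\alpha\le C\eps_1$. The rescaling divides the strengths by $\bar\rho\alpha$, and so
\begin{equation}\label{pat}
\bar\rho\big(\cJ(\bar v)-\log(\bar\rho\alpha)\big)\le\cJ_\delta(U)+C\eps_1|\log\eps_1| .
\end{equation}

\emph{Step 4: conclusion.} Take $\bar\rho=\ell=1$. Join two branching layers with $d=\frac14$ and $d_{j_*}$ comparable to $\delta$, and reparametrize $y$ in each sublayer to make the result smooth in $y$. This gives an admissible $U$ for which $e$ and $\cJ_\delta(U)$ are bounded independently of $\delta$ and $B$, since $\sum_jd_j|\log d_j|<\infty$. By \eqref{pat}, $\gamma<\infty$. Now \eqref{red} follows from \eqref{coer} if $e$ exceeds a suitable constant $E$, and from \eqref{pat} with small $\eps_1$ if $e\le E$.
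\end{proof}

Next we split the logarithm at a scale $R>0$ as $-\log|s|=q(s)+g(s)$, where
\[
q(s)\coloneqq\int_0^R\Lambda\Big(\frac sr\Big)\frac{\mathrm dr}r=\Big(\log\frac R{|s|}-1+\frac{|s|}R\Big)1_{|s|<R} .
\]
The function $q$ is nonnegative, convex and of class $C^1$ on $(0,\infty)$, and has integral $R$. The function $g$ is continuous, with $g(0)=1-\log R$. From $\hat q(k)=\int_0^R2(1-\cos kr)(kr)^{-2}\de r$ and $\hat g=\pi/|k|-\hat q$ we get
\begin{equation}\label{qg}
0\le\hat q(k)\le\frac{CR}{1+R|k|},\qquad\hat g(k)\ge\frac{\pi}{|k|(1+CR|k|)} .
\end{equation}

\begin{lemma}\label{line}
Let $s_1\le\dots\le s_N$ lie in an interval of length $L'-R$, and let $\bar s\coloneqq L'/N$. Define
\[
\mathfrak d\coloneqq\sum_{k<N}\min\Big\{\Big|\frac{s_{k+1}-s_k}{\bar s}-1\Big|^2,1\Big\}+\sharp\Big\{k<l:\ s_l-s_k\le\frac{\bar s}2\Big\}
\]
if $\bar s\le R/2$, and $\mathfrak d\coloneqq0$ otherwise. Then
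\[
\sum_{k\ne l}q(s_k-s_l)\ge\frac{RN^2}{L'}+Ng(0)-N\log\frac{2\pi N}{L'}-C\frac{L'}R+c\,\mathfrak d .
\]
\end{lemma}
\begin{proof}
Extend the sequence by $s_{k+N}=s_k+L'$. The new pairs are at distance at least $R$ and do not interact. For each $p\ge1$, the mean of $s_{k+p}-s_k$ over $1\le k\le N$ is $p\bar s$. Hence
\[
\sum_{k\ne l}q(s_k-s_l)=2N\sum_{p\ge1}q(p\bar s)+2\sum_{p\ge1}\sum_{k=1}^Nb(s_{k+p}-s_k,p\bar s),
\]
where $b(s,s')\coloneqq q(s)-q(s')-q'(s')(s-s')\ge0$. Suppose $\bar s\le R/2$. Since $q''(s)=s^{-2}$ on $(0,R)$, we have $b(s,\bar s)\ge c\min\{|s/\bar s-1|^2,1\}$, and $b(s,p\bar s)\ge c$ whenever $s\le\bar s/2$. So the last sum is at least $c\,\mathfrak d$. Finally, with $u\coloneqq R/\bar s$,
\[
2\sum_{p\ge1}q(p\bar s)=u+1-\log(2\pi u)+O(1/u).
\]
This is Stirling's formula for $u\ge1$, and it is obvious for $u<1$, when the sum vanishes.
\end{proof}

We now turn to configurations of $n$ dislocations. We fix $\delta\in(0,1]$, $M\ge1$, and the scales
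\[
D\coloneqq n^{-1/4},\qquad h\coloneqq n^{-3/4}=D^3=\frac1{nD},\qquad R\coloneqq Mh,\qquad D\ll L=L_n\ll1 .
\]
The symbol $o(1)$ refers to $n\to\infty$ with all other parameters fixed, and is uniform in the configuration unless it comes from the convergence of $\mu^n$. With $\omega\coloneqq n\mu^n-n\rho_\Omega$, we define
\begin{gather*}
G\coloneqq\frac1n\iint[g](x-x')\de\omega\de\omega\ge0,\\
m_\delta(x)\coloneqq\frac{hn}L\,\mu^n\big(x+[0,\delta D)\times[0,L)\big),\qquad S_\delta\coloneqq-\frac1\delta\int m_\delta\log m_\delta\de x .
\end{gather*}
Note that $\int m_\delta=\delta$, and that $G$ decreases as $M$ increases.

Consider the randomly translated grid of Theorem~\ref{T2}(iv). For each nonempty cell and each $t\in\R$, we apply Lemma~\ref{line} to the numbers $a_{j,2}+ta_{j,1}$, where $a_j$ ranges over the dislocations in the cell, with $L'\coloneqq L+|t|\delta D+R$. We define the \emph{defect}
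\[
\cD\coloneqq\frac1n\,\E\sum_{\text{cells}}\int_\R\mathfrak d\;w(t)\de t .
\]
Two points with difference $x$ share a cell with probability $\Lambda(x_1/\delta D)\Lambda(x_2/L)$. Writing $N$ for the number of dislocations in a cell, and $a_{ij}\coloneqq a_i-a_j$, we therefore have
\begin{gather}
-\frac1n\,\E\sum_{\text{cells}}N\log\frac{hN}L=S_\delta,\label{id1}\\
\frac h{nL}\,\E\sum_{\text{cells}}N^2=\frac h{nL}\sum_{i,j}\Lambda\Big(\frac{a_{ij,1}}{\delta D}\Big)\Lambda\Big(\frac{a_{ij,2}}L\Big)=\frac1\delta\int m_\delta^2\de x.\label{id2}
\end{gather}

\begin{lemma}\label{smooth}
Fix $\theta\in(0,1]$ and let $F\coloneqq(\mu^n-\rho_\Omega)*\varphi_{\theta D}$. For large $n$,
\[
n\cQ(F)\le(1+o(1))G,\qquad\|F\|_2^2+\|\partial_2F\|_2^2\le C\theta^{-4}G,\qquad\frac1\delta\int m_\delta^2\le\int m_1^2\le C(1+G).
\]
\end{lemma}
\begin{proof}
Since $R\ll D$ and $\hat\varphi$ decays rapidly, the function $|\hat\varphi(\theta D\xi)|^2(1+CR|\xi_2|)$ is at most $1+o(1)$. For large $n$ it is also at most $C(\theta D|\xi|)^{-4}=Cn\theta^{-4}|\xi|^{-4}$. By \eqref{fourier}, \eqref{slice}, and \eqref{qg}, these bounds give the estimates for $\cQ(F)$ and $\partial_2F$. The estimate for $F$ follows from Poincar\'e's inequality in $x_2$.

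The middle expression in \eqref{id2} increases with $\delta$. Moreover, $m_1$ is bounded by $C$ times an average of translates of $\mu^n*\varphi_D$, which differs by a bounded function from $F$ with $\theta=1$. This proves the last claim.
\end{proof}

\begin{lemma}\label{split}
For large $n$, every configuration satisfies $W(\omega)\ge-\frac34n\log n-Cn$. Along any sequence of configurations for which $W(\omega)/n+\frac34\log n$ is bounded above, $G$ is bounded, $\mu^n$ converges weakly-* to $\rho_\Omega$, and
\begin{equation}\label{main}
\frac{W(\omega)}n\ge-\frac34\log n-\log2\pi+G+S_\delta+c\,\cD-\frac C{\delta M}-o(1).
\end{equation}
\end{lemma}
\begin{proof}
Fix $\eta>0$ and a smooth even function $\chi_0$, supported in $(-2,2)$, with $\chi_0(0)=1$ and $\Lambda\le\chi_0\le\Lambda+\eta$. Set
\[
\chi(x)\coloneqq\chi_0\Big(\frac{x_1}{\delta D}\Big),\qquad T(s)\coloneqq\frac RL\Lambda\Big(\frac sL\Big),\qquad K\coloneqq[q-T]\,\chi .
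\]
The kernel $V-K=[g+T]+[q-T](1-\chi)$ is continuous, and its value at the origin is $g(0)+T(0)$. Since $\cB\ge0$, we obtain $W(\omega)\ge I_1+I_2+I_3$, where
\begin{align*}
I_1&\coloneqq\iint(V-K)(x-x')\de\omega\de\omega,\\
I_2&\coloneqq\sum_{i\ne j}([q]\chi)(a_{ij})-\sum_{i,j}([T]\chi)(a_{ij})-ng(0),\\
I_3&\coloneqq n^2\int K*\rho_\Omega\ \mathrm d(\rho_\Omega-2\mu^n).
\end{align*}

\emph{Step 1: $I_1\ge(1-o(1))nG$.} Since $\hat T\ge0$, it is enough to show that the transform of $[q-T](1-\chi)$ is bounded by $o(1)$ times that of $[g]$. At $\xi=(tk,k)$ this transform equals
\[
\frac{2\pi}{|k|}\,(\hat q-\hat T)(k)\,(w-w*\varpi_r)(t),\qquad r\coloneqq\frac1{\delta D|k|},
\]
where $\varpi_r$ is the rescaling to scale $r$ of the even Schwartz function $\hat\chi_0/2\pi$, of integral one. We claim that
\[
|w-w*\varpi_r|\le C_{\chi_0}(r^2+r^3)\,w .
\]
For $r\le1$ this follows from Taylor's formula and \eqref{w}. For $r\ge1$ it follows from $|w*\varpi_r(t)|\le C_{\chi_0}r^{-1}(1+|t|/r)^{-4}$.

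The functions $q$ and $T$ are even and have the same integral, so $|\hat q-\hat T|\le CRL^2k^2$. We also have $|\hat q-\hat T|\le CR/(1+R|k|)$. Use the first bound for $D|k|\le1$ and the second for $D|k|\ge1$. With \eqref{qg}, they give
\[
|\hat q-\hat T|\,(r^2+r^3)\le C_\delta\Big(\frac{RL^2}{D^3}+\frac RD\Big)\hat g=C_\delta M(L^2+D^2)\,\hat g=o(1)\,\hat g .
\]

\emph{Step 2: the term $I_2$.} Since $[q]\ge0$ and $\chi_0\ge\Lambda$, the first sum in $I_2$ is at least the expected sum of $[q](a_{ij})$ over the pairs $i\ne j$ that share a cell. We apply Lemma~\ref{line} in each cell and integrate against $w(t)\de t$. There are at most $C/(\delta DL)$ nonempty cells. Moreover $L'\ge L$, $\int L'w\le CL$, and $\int w/L'\ge(1-o(1))/L$. Using \eqref{id1} and \eqref{id2}, we find
\[
\frac1n\sum_{i\ne j}([q]\chi)(a_{ij})\ge(1-o(1))\frac M\delta\int m_\delta^2+g(0)+\log\frac h{2\pi}+S_\delta+c\,\cD-\frac C{\delta M}.
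\]
For $|x_1|\le2D$, the Lipschitz bound on $T$ and the decay of $w$ give
\[
|[T](x)-T(x_2)|\le C\,\frac RL\,\frac DL\Big(1+\frac{|x_2|}L\Big)^{-2}.
\]
Grouping the dislocations in cells of size $D\times L$, and using Cauchy--Schwarz and \eqref{id2}, we see that
\[
\sum_{i,j}1_{|a_{ij,1}|\le2D}\Big(1+\frac{|a_{ij,2}|}L\Big)^{-2}\le C\,\frac{nL}h\int m_1^2 .
\]
Since $\chi_0\le\Lambda+\eta$, it follows that
\[
\frac1n\sum_{i,j}([T]\chi)(a_{ij})\le\frac M\delta\int m_\delta^2+CM(\eta+o(1))\int m_1^2 .
\]
The leading terms cancel in $I_2$. By Step 1 and Lemma~\ref{smooth},
\begin{equation}\label{pre}
\frac{W(\omega)}n\ge\log\frac h{2\pi}+G+S_\delta+c\,\cD-\frac C{\delta M}-CM(\eta+o(1))(1+G)+\frac{I_3}n .
\end{equation}

\emph{Step 3: conclusion.} We have $\|K\|_1\le CRD=CM/n$, so $|I_3|\le CMn$. Take first $\delta=M=1$ and $\eta$ small. By Jensen's inequality and Lemma~\ref{smooth}, $S_1\ge-\log(C(1+G))$. Then \eqref{pre} gives
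\[
\frac{W(\omega)}n\ge-\frac34\log n+\frac G4-C .
\]
This proves the first claim, and the boundedness of $G$ for $M=1$, hence for every $M$. By Lemma~\ref{smooth}, $\cQ(F)\to0$. So, by \eqref{fourier}, every weak-* limit of $\mu^n-\rho_\Omega$ is independent of $x_2$. Having compact support, it vanishes.

The kernel $K$ has integral zero on every vertical line, so $K*\rho=0$. The part of $\|nK\|_1$ outside any fixed neighborhood of the origin tends to zero. Hence $nK*\rho_\Omega$ is bounded and tends to zero locally uniformly in $\Omega$. As $\mu^n$ converges to $\rho_\Omega$, we get $I_3=o(n)$. Since $\eta$ is arbitrary, \eqref{pre} implies \eqref{main}.
\end{proof}

The last lemma connects the right-hand side of \eqref{main} with the reduced problem.

\begin{lemma}\label{meso}
Consider a sequence as in Lemma~\ref{split}. For every $\eps>0$ there is $\delta_0>0$ such that, for all $\delta<\delta_0$ and $M\ge1$,
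\[
\liminf_{n\to\infty}(G+S_\delta)\ge e_*+\log2\pi-\eps .
\]
\end{lemma}
\begin{proof}
Fix $\delta$, a small $\theta$, and a large $B$. Let $\tilde\mu$ and $\tilde\rho$ be obtained from $\mu^n$ and $\rho_\Omega$ by convolution with $\varphi_{\theta D}$, and then with $\psi_L$ in $x_2$. Use the coordinates $z=x_1/D$ and $y=x_2$, and divide the $z$-axis into intervals $I$ of length $B$. On each $I$ and for each $y$, let $U(\cdot,y)$ be the solution of
\[
U_{zz}=\tilde\mu-\tilde\rho
\]
that is orthogonal in $L^2(I)$ to affine functions. In this proof, norms are taken with respect to $\mathrm dx_1\de x_2$.

\emph{Step 1: the elastic term.} Since $U_y$ is also orthogonal to affine functions, there is $\Phi$ with $\Phi(\cdot,y)\in H^2_0(I)$ and $\Phi_{zz}=U_y$ on every $I$. It satisfies $\|\Phi\|_2\le CB^2\|U_y\|_2$. Let $\tilde\Phi$ be its convolution with $\psi_L$ in $x_2$. Integration by parts and \eqref{fourier} give
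\[
\|U_y\|_2^2=\int\partial_2F\;\tilde\Phi\de x\le\big(2\kappa\cQ(F)\big)^{1/2}\Big(\frac1{(2\pi)^2}\int P(\xi)\big|\widehat{\tilde\Phi}\big|^2\de\xi\Big)^{1/2}.
\]
We have $\|\partial_1^2\tilde\Phi\|_2\le D^{-2}\|U_y\|_2$ and $\|\partial_2^2\tilde\Phi\|_2\le CB^2L^{-2}\|U_y\|_2=o(D^{-2})\|U_y\|_2$. Moreover, $P(\xi)\le(1+\eta)P(1,0)\xi_1^4+C_\eta\xi_2^4$ for every $\eta>0$. Since $D^{-4}=n$, Lemma~\ref{smooth} yields
\begin{equation}\label{el}
A\|U_y\|_2^2\le(1+o(1))\,n\cQ(F)\le G+o(1).
\end{equation}

\emph{Step 2: boxes.} For each $I$, consider the connected components $Y$ of the set of heights $y$ for which the segment $DI\times\{y\}$ is at distance less than $2L$ from $\Omega$. We call the rectangles $Q=DI\times Y$ boxes. They cover $\Omega$, their total area tends to $|\Omega|$, and $U$ vanishes on their horizontal sides.

The height $\ell_Q$ of the box containing $x$ is at least $\ell(x)$, and it converges to $\ell(x)$ for almost every $x\in\Omega$. Indeed, by the area formula, almost every vertical line meets $\partial\Omega$ only at points with a nonvertical tangent, and at such points it passes from $\Omega$ to the exterior of $\overline\Omega$.

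Let $\bar\rho_Q$ be the maximum of $\rho$ within distance $D$ of $DI$. Then
\[
\bar\rho_Q+U_{zz}=\tilde\mu+(\bar\rho_Q-\tilde\rho)\ge0,
\]
so $U$ is admissible in each box. Also $\bar\rho_Q-\tilde\rho$ tends to zero in $L^2$ on the union of the boxes.

\emph{Step 3: the entropy.} Let $m'(x)\coloneqq\int_0^\delta\tilde\mu(x+Dze_1)\de z$. We have $\|m_\delta-m_\delta*\varphi_{\theta D}\|_1\le C\theta+o(1)$. Both $m_\delta*\varphi_{\theta D}$ and $m'$ are averages of vertical translates, by at most $L$, of one and the same horizontal integral of $F+\rho_\Omega*\varphi_{\theta D}$. By the bound on $\partial_2F$, their $L^1$ distance is $o(1)$. Furthermore, $m'$ is dominated by finitely many translates of $Cm_1$. So it is bounded in $L^2$, independently of $\theta$.

In each box let $m''\coloneqq\lambda_y([z,z+\delta))$, with $\lambda_y$ as in the definition of $\cJ_\delta$. Up to a term that tends to zero in $L^2$, the function $m''$ is at most $m'$, and equals $m'$ except on a set of area $O(1/B)$ along the sides of the boxes. Hence
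\[
\|m_\delta-m''\|_1\le C'(\theta+B^{-1/2})+o(1),
\]
where $C'$ depends on the bound for $G$. By (H4) and \eqref{el},
\[
G+S_\delta\ge\sum_Q|Q|\,\cJ_\delta(U|_Q)-r(\theta,B)-o(1),
\]
where $r(\theta,B)\to0$ as $\theta\to0$ and $B\to\infty$, for fixed $\delta$.

Finally we apply Lemma~\ref{reduced}, using \eqref{red} when $\ell_Q\ge\ell_0$ and the bound $\cJ_\delta\ge-C$ otherwise. By dominated convergence, the lower limit of the sum is at least
\[
\int_\Omega\rho\Big(\gamma+\frac14\log\frac A{\rho^3\ell^2}\Big)\de x-\frac\eps2-C\int_{\{\ell\le\ell_0\}}(1+|\log\ell|)\de x,
\]
provided that $\delta<\delta_0(\eps,\ell_0)$ and $B$ is large. The function $\log\ell$ is integrable, because $\ell\ge\dist(\cdot,\partial\Omega)$. We conclude by choosing $\ell_0$ small.
\end{proof}

\section{Proofs of the main results}\label{sec4}

\begin{proposition}[Upper bound]\label{upper}
We have $\inf\cE_0\le\kappa n\big(-\frac34\log n+e_*\big)+o(n)$.
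\end{proposition}
\begin{proof}
Fix a pattern of small mesh $d$, with energy $\cJ$, and an integer $M\ge2$. Let $\sigma\coloneqq n^{-1/20}$. Attach branching layers below and above the pattern, with $d_{j_*}$ comparable to $\sigma$, and subtract from the result its mean in $z$ at each height. We obtain a function $v$ on $\R\times[-2d,1+2d]$ that vanishes on the boundary of this strip. The functions $v$ and $v_z$ are bounded uniformly in $n$, and $v_y$ converges in $L^2$ on a period. The layers add $O(d^3)$ to the term $B^{-1}\iint v_y^2$, and the subtraction can only decrease it. Below, implicit constants may depend on the pattern and on $M$, except in the terms $O(d^3)$, $O(d|\log d|)$, and $O(\log M)$.

\emph{Step 1: continuous walls.} Take the squares of the grid $\sigma\Z^2$ that are at distance at least $\sigma$ from $\R^2\setminus\Omega$, and join them into maximal vertical stacks. We obtain $O(\sigma^{-2})$ rectangles $Q$ of width $\sigma$, which cover $\Omega$ up to an area $O(\sigma)$. The height $\ell_Q$ of the rectangle containing $x$ is at least $c\dist(x,\partial\Omega)$ and converges to $\ell(x)$. Set
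\[
\rho_Q\coloneqq\min_Q\rho,\qquad\ell'\coloneqq\frac{\ell_Q}{1+4d},\qquad D'\coloneqq\Big(\frac{\ell'^2}{An\rho_Q}\Big)^{1/4}.
\]
Uniformly in $Q$ we have $D'=o(\sigma^3)$ and $nD'\ge c\sigma^{1/2}n^{3/4}$. In $Q$ we define
\[
u(x)\coloneqq n\rho_QD'^2\,\zeta(x_1)\,v(x_1/D',y),
\]
where $y=x_2/\ell'+\text{const}$ ranges over $[-2d,1+2d]$. Here $0\le\zeta\le1-\sigma$ is a smooth cutoff at scale $\sigma^2$. It vanishes near the vertical sides of $Q$, and equals $1-\sigma$ at distance more than $\sigma^2$ from them. We set $u=0$ outside the rectangles, and
\[
\bar\nu\coloneqq n\rho_\Omega+\partial_1^2u .
\]
In $Q$ this measure equals $n\rho_Q\zeta(1+v_{zz})+n\big(\rho-\rho_Q\zeta+O(D'/\sigma^2)\big)$. Hence $\bar\nu\ge0$ for large $n$, and $\bar\nu$ has mass $n$.

Let $p\in\R^2$ minimize the quadratic form of $\C$ at $e_2\otimes e_2+p\otimes e_1$. The minimum is $1/P(1,0)=2\kappa A$. For every $\Phi\in C_c^\infty(\Omega)$, the field
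\[
\beta\coloneqq\partial_1u\,\mathsf J-\partial_2u\,e_2\otimes e_2-p\otimes\nabla\Phi
\]
has curl $e_1\partial_1^2u$. Since $v_y$ has mean zero in $z$, its limit can be approximated in $L^2$ by $\phi_z$, with $\phi$ smooth, periodic in $z$, and compactly supported in $y$. Take $\Phi\coloneqq n\rho_QD'^3\zeta\phi/\ell'$ in each $Q$. Then $\partial_1\Phi$ approximates $\partial_2u$, while $\partial_2\Phi$ is smaller by the factor $D'/\ell'=o(1)$. Therefore
\begin{equation}\label{up1}
\begin{split}
\cQ_\Omega(\bar\nu-n\rho_\Omega)&\le A\|\partial_2u\|_2^2+o(n)\\
&\le\sum_Qn\rho_Q\sigma\ell'\,\frac1B\int_{-2d}^{1+2d}\!\!\int_0^Bv_y^2\de z\de y+o(n).
\end{split}
\end{equation}

We now cut $\bar\nu$ into pieces $\bar\nu_k$ of integer mass, and sample them independently as in \eqref{sample}. In Steps 2 and 3 we use only the walls that lie in the region where $\zeta=1-\sigma$.

\emph{Step 2: the walls of the pattern.} These have mass $\lambda=(1-\sigma)n\rho_QD'm_k(y)$ per unit height, and their angle with the vertical is $O(D'/\ell')=o(1)$. Cut each wall into consecutive arcs of mass $M$, leaving a remainder of smaller mass. If $\Gamma\colon[0,M]\to\Omega$ parametrizes an arc by mass, we place dislocations at $\Gamma(s+j)$ for $j=0,\dots,M-1$, with $s$ uniform in $(0,1)$.

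After translation and dilation by $\lambda$, the map $\Gamma$ converges in $C^1$ to $s\mapsto se_2$, uniformly over the arcs. In particular $\|\nu_k-\bar\nu_k\|_*\le CM/\lambda$, and $\cB(\nu_k-\bar\nu_k)\le C$ by \eqref{B1}. Since $V(x)=V(\lambda x)+\log\lambda$, we obtain
\begin{align*}
\E\,W(\nu_k-\bar\nu_k)&\le-M\log\lambda-\sum_{0\le j\ne j'<M}\log|j-j'|+\int_0^M\!\!\int_0^M\log|s-s'|\de s\de s'+C\\
&=-M\log(2\pi\lambda)+O(\log M).
\end{align*}
The last equality is Stirling's formula for $\prod_{j<M}j!$. Summing over the arcs, these walls contribute at most
\begin{equation}\label{up2}
\sum_Qn\rho_Q\sigma\ell'\Big(-\log(2\pi n\rho_QD')-\frac1B\int_0^1\sum_km_k\log m_k\de y\Big)+Cn\frac{\log M}M+o(n).
\end{equation}
Here we have used that the discarded mass is $O(n\sigma)=o(n/\log n)$, as shown in Step 4.

\emph{Step 3: the branching layers.} Cut each wall of the $j$-th sublayer, $j<j_*$, into segments of mass one, leaving a remainder, and sample one point from each segment. The segments have length $O((\ell'/(nD'))^{1/2})=o(\sigma)$. By \eqref{B1}, a segment of length $r$ contributes at most $\log r+C$. By Jensen's inequality, the mean contribution along a wall is at most $-\log(n\rho_QD'd_j)+C$. The layers therefore contribute at most
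\begin{equation}\label{up3}
-\sum_Qn\rho_Q\sigma\,4d\ell'\log(2\pi n\rho_QD')+n\,O(d|\log d|)+o(n).
\end{equation}

\emph{Step 4: the rest.} What remains of $\bar\nu$ consists of its absolutely continuous part, which has density at most $Cn$, of the walls near the vertical sides of the rectangles, of the last sublayers, and of $O(\sigma^{-3}n^{1/4})$ remainders of bounded mass. Its mass is an integer $N'=O(n\sigma)$. We sample $N'$ independent points $X$ from the normalized measure $\bar\nu'$. By \eqref{one}, each of them contributes
\[
\E\,W(\delta_X-\bar\nu')=\E\,W(\delta_X-\rho_\Omega)-\cQ_\Omega(\bar\nu'-\rho_\Omega)\le C\,\E\big(1+|\log\dist(X,\partial\Omega)|\big).
\]
All walls are at distance at least $\sigma$ from $\partial\Omega$, so the total is $O(n\sigma\log n)=o(n)$.

Some realization has energy at most the mean \eqref{sample}. We add \eqref{up1}, \eqref{up2}, and \eqref{up3}, and use
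\[
\sum_Q\rho_Q|Q|=1-O(\sigma),\qquad\log(n\rho_QD')=\frac34\log n+\frac14\log\frac{\rho_Q^3\ell'^2}A .
\]
This gives
\[
\limsup_{n\to\infty}\Big(\frac{\inf\cE_0}{\kappa n}+\frac34\log n\Big)\le e_*-\gamma+\frac{\cJ}{1+4d}+Cd|\log d|+C\frac{\log M}M .
\]
We conclude by letting $M\to\infty$, and then $d\to0$ with $\cJ\to\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The infimum is finite for large $n$ by Lemma~\ref{split}. By Proposition~\ref{upper}, Lemmas~\ref{split} and~\ref{meso} apply to configurations whose energy is within $o(n)$ of the infimum. Since $\cD\ge0$, they give the matching lower bound when we let $M\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Statement (i) is contained in Lemma~\ref{split}. Choose $M\coloneqq\delta^{-2}$. Comparing \eqref{main} and Lemma~\ref{meso} with Proposition~\ref{upper}, we find
\begin{equation}\label{def0}
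\lim_{\delta\to0}\limsup_{n\to\infty}\cD=0 .
\end{equation}

Let the index $i$, the grid, and a number $t\in[-1,1]$ be independent and uniformly distributed. We say that an event is \emph{likely} if its probability tends to one when first $n\to\infty$ and then $\delta\to0$. Fix an integer $p\ge4$ and a small $\eps>0$, and set
\[
\tilde a_j\coloneqq\frac{N_i}L(a_j-a_i),\qquad\pi_j(t)\coloneqq\tilde a_{j,2}+t\,\tilde a_{j,1} .
\]

\emph{Step 1: the cell of $a_i$.} The cells with fewer than $4L/R$ dislocations contain at most $Cn/(\delta M)=C\delta n$ dislocations altogether. Hence $N_i\ge4L/R$ is likely, and we restrict to this event. On it, for $t$ in any bounded set and for large $n$, we have $L'=(1+o(1))L$ and $\bar s\le R/2$ in Lemma~\ref{line}. Since $R\ll\delta D$, it is also likely that every dislocation with $|\tilde a_j|\le p$ belongs to the cell of $a_i$.

\emph{Step 2: the projections form a lattice.} Order the numbers $\pi_j(t)$ of the cell. There are $o(n)$ nonempty cells, so it is likely that $\pi_i(t)=0$ is not among the first or the last $p+1$ of them. The density $w$ is bounded below on bounded sets. By \eqref{def0} and the first term of $\mathfrak d$, it is thus likely that the $2p+2$ gaps nearest to $\pi_i(t)$ differ from $1$ by less than $\eps/(p+1)$. Then exactly $2p+1$ of the numbers $\pi_j(t)$ lie in $[-p-\frac12,p+\frac12]$, one within $\eps$ of each integer.

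\emph{Step 3: these projections come from a single wall.} Consider a dislocation of the cell with $|\tilde a_{j,1}|\ge\eps$ such that $|\pi_j(t)|\le p+1$ for some $t\in[-1,1]$. The set $\{t\in\R:|\pi_j(t)|\le p+1\}$ is an interval, and its length is $2p+2$ times that of the interval $\{t\in\R:|\pi_j(t)|\le\frac12\}$. The latter is contained in $\{|t|\le1+(p+2)/\eps\}$, and on it the pair $(i,j)$ is counted by the second term of $\mathfrak d$. Summing over $i$ and $j$, we obtain
\[
\mathbb P\big(\text{some $a_j$ in the cell has }|\tilde a_{j,1}|\ge\eps\text{ and }|\pi_j(t)|\le p+1\big)\le C_{p,\eps}\,\cD .
\]
By \eqref{def0}, it is likely that there is no such dislocation.

\emph{Step 4: conclusion.} On the intersection of these likely events, the $2p+1$ points $\tilde a_j$ found in Step 2 are within $3\eps$ of the points $ke_2$, $|k|\le p$. Every dislocation with $|\tilde a_j|\le p/2$ is one of them, because it lies in the cell and has $|\pi_j(t)|\le p$. In particular,
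\[
\Big|\frac{N_id_i}L-1\Big|\le3\eps .
\]
This proves (iv). Since $p$ and $\eps$ are arbitrary and statement (ii) does not involve $\delta$, it also proves (ii).

On the same event, $n^{3/4}d_i$ is comparable to $L/(hN_i)$, which is at most $M/4$ by Step 1. On the other hand, $\E(hN_i/L)=\delta^{-1}\int m_\delta^2$ is bounded, by \eqref{id2} and Lemma~\ref{smooth}. Fixing $\delta$ small and using Markov's inequality, we obtain (iii).
\end{proof}

\end{document}
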